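\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{properties}[theorem]{Properties}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Surjectivity of all nontrivial word maps on $\PSL(2,K)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a free group of rank $n\ge2$, and let the field $K$ be algebraically closed and of characteristic zero. Bandman and Zarhin proved that each word lying in the first derived subgroup of $F$, but not in the second, maps $\PSL(2,K)^n$ onto $\PSL(2,K)$. We give a short elementary proof, which counts the roots of one polynomial in one variable. It applies to every word $w\ne1$.
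\end{abstract}
\maketitle

\section{Introduction}

Much recent work concerns the images of word maps on algebraic groups; see \cite{GKP2} and \cite{GKP3} for surveys.

Let $F$ be the free group on $g_1,\dots,g_n$, where $n\ge 2$, and let
\begin{equation}\label{word}
w=g_{n_1}^{m_1}g_{n_2}^{m_2}\cdots g_{n_k}^{m_k}\in F,\qquad m_i\ne0 .
\end{equation}
Substituting elements of a group $G$ for the generators gives the \emph{word map} $w:G^n\to G$. Its image $w_G$ contains the identity and is stable under conjugation. In particular, conjugate words have the same image. The word is \emph{surjective} on $G$ if $w_G=G$.

By Borel's theorem \cite{Bo}, every $w\neq1$ is dominant on a connected semisimple algebraic group. Surjectivity is more delicate: for instance, $g_1^2$ is not surjective on $\SL(2,\mathbb C)$. The following is recorded as open in \cite{JS} and, for words that are not proper powers, in \cite{BZ} and \cite{GKP3}.

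\medskip
\noindent{\bf Question.} Is every word $w\ne1$ surjective on $\PSL(2,\mathbb C)$?
\medskip

From now on $K$ is an algebraically closed field of characteristic zero, and
$$G=\SL(2,K),\qquad F^{(1)}=[F,F],\qquad F^{(2)}=[F^{(1)},F^{(1)}].$$

The main theorem of Bandman and Zarhin \cite[Theorem 1.3]{BZ} says that every $w\in F^{(1)}\setminus F^{(2)}$ is surjective on $\PSL(2,K)$. Their proof has two independent parts. Semisimple elements are obtained from the non-constancy of $\tr w$ on $G^n$ (a consequence of Borel's theorem) and a lemma on regular functions on $G^n$. Unipotent elements are obtained from a variant of the Magnus embedding of $F/F^{(2)}$, which explains the restriction on $w$. Gordeev, Kunyavski\u\i\ and Plotkin reproved and extended the theorem \cite{GKP1}, \cite{GKP2}; the treatment in \cite[Section 4.3]{GKP2} again rests on the Magnus embedding. Certain words in $F^{(2)}$ are handled in \cite[Section 9]{BZ}, \cite{GG} and \cite{JS}.

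We shall verify the following two properties.

\begin{properties}\label{properties}\leavevmode
\begin{description}
\item[a] every $z\in G$ with $\tr z\ne\pm2$ lies in $w_G$;
\item[b] some non-scalar $z\in G$ with $\tr z=2$ \emph{or} $\tr z=-2$ lies in $w_G$.
\end{description}
\end{properties}

Leaving the sign in {\bf b} undecided costs nothing in $\PSL(2,K)$, and it is what makes the proof short. Along a polynomial curve in $G^n$, the trace of $w$ is a polynomial $f(t)$. Every scalar value of $w$ gives a multiple root of $f^2-4$. But if $f$ is not constant, then $f^2-4$ has a simple root. This argument needs neither the Magnus embedding nor any algebraic geometry, and the derived series plays no role in it.

\begin{theorem}\label{main}
Every word $w\ne1$ is surjective on $\PSL(2,K)$. In particular, so is every $w\in F^{(1)}\setminus F^{(2)}$.
\end{theorem}

Thus the answer to the Question is affirmative. We know of no earlier proof of this, but the ingredients have precedents. Deducing {\bf a} from the values of the trace follows \cite[Proposition 2.2]{BZ}. Polynomial families of matrices serve the same purpose in \cite[Section 2.2]{GKP3}, after Hui, Larsen and Shalev. The leading term computation in Lemma~\ref{curve} is the classical way to see that generic transvections generate a free group; compare the use of trace polynomials in \cite{BMS}. The root count in Lemma~\ref{simple} is the easiest case of the Mason--Stothers theorem \cite{St}, \cite{Ma}. The closest earlier approach to {\bf b} is that of Jezernik and S\'anchez \cite{JS}. They reduce the search for a unipotent value to finding a suitable root of a polynomial in one variable, and they do this for double commutators by explicit computation. None of these works is needed for the proofs below.

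In Section~\ref{semisimple} we write down the curve and obtain {\bf a}. In Section~\ref{unipotent} the same curve gives {\bf b} and Theorem~\ref{main} (see Corollary~\ref{joint}). Section~\ref{example} contains an example.

\section{Semisimple elements}\label{semisimple}

We first recall a standard fact.

\begin{lemma}\label{conj}
Two non-scalar matrices in $G$ with the same trace are conjugate in $G$. Hence, if one of them lies in $w_G$, so does the other.
\end{lemma}

\begin{proof}
If $z\in G$ is not scalar, some $e\in K^2$ gives a basis $e,ze$. In this basis $z$ has the matrix
$\left(\begin{smallmatrix}0&-1\\1&\tr z\end{smallmatrix}\right)$.
So the two matrices are conjugate in $\GL(2,K)$. Divide the conjugating matrix by a square root of its determinant.
\end{proof}

Put $n_{k+1}=n_1$. Until Corollary~\ref{joint} we consider words \eqref{word} such that
\begin{equation}\label{cyclic}
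k\ge2\quad\text{and}\quad n_i\ne n_{i+1}\ \text{ for } i=1,\dots,k.
\end{equation}
For $j=1,\dots,n$ let
$$X_j(t)=\begin{pmatrix}1-jt&t\\-j^2t&1+jt\end{pmatrix}\in\SL(2,K[t]),$$
and put
$$W(t)=w(X_1(t),\dots,X_n(t))\in\SL(2,K[t]).$$
Then $W(\tau)\in w_G$ for every $\tau\in K$.

\begin{lemma}\label{curve}
If $w$ satisfies \eqref{cyclic}, then the polynomial $\tr W(t)$ has degree $k$.
\end{lemma}

\begin{proof}
We have $X_j=\id+t\,u_jv_j$, where $u_j$ is the column $\binom1j$ and $v_j$ is the row $(-j,\,1)$. Note that $v_iu_j=j-i$. In particular $(u_jv_j)^2=0$, so $X_j^m=\id+mt\,u_jv_j$ for all $m\in\mathbb Z$. Therefore
$$W(t)=\prod_{i=1}^k\bigl(\id+m_it\,u_{n_i}v_{n_i}\bigr).$$
The trace has degree at most $k$, and its coefficient of $t^k$ is
\[
m_1\cdots m_k\,\tr(u_{n_1}v_{n_1}\cdots u_{n_k}v_{n_k})
=\prod_{i=1}^k m_i\,(n_{i+1}-n_i)\ne0.\qedhere
\]
\end{proof}

\begin{corollary}\label{propa}
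A word satisfying \eqref{cyclic} has Property~{\bf a}.
\end{corollary}

\begin{proof}
Let $\tr z\ne\pm2$. By Lemma~\ref{curve}, $\tr W(\tau)=\tr z$ for some $\tau\in K$. Neither $z$ nor $W(\tau)$ is scalar, so Lemma~\ref{conj} applies.
\end{proof}

\section{Word maps and unipotent elements}\label{unipotent}

\begin{lemma}\label{simple}
Suppose that $M(t)=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL(2,K[t])$ has non-constant trace $f=a+d$. Then there is $\tau\in K$ such that $M(\tau)$ is not scalar and has trace $2$ or $-2$.
\end{lemma}

\begin{proof}
Since $ad-bc=1$, we have
$$\Delta:=f^2-4=(a-d)^2+4bc.$$
Let $\tau_1,\dots,\tau_r$ be the distinct roots of $\Delta$, with multiplicities $e_1,\dots,e_r$. Then $\sum e_i=2\deg f$.

Assume that every $M(\tau_i)$ is scalar. Then $a-d$, $b$ and $c$ all vanish at $\tau_i$, so the formula for $\Delta$ gives $e_i\ge2$. The derivative $\Delta'=2ff'$ is divisible by $(t-\tau_i)^{e_i-1}$. As $f(\tau_i)=\pm2\neq0$, so is $f'$. Finally, $f'\ne0$ because the characteristic is zero. Hence
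$$\deg f'\ \ge\ \sum_{i=1}^r(e_i-1)\ \ge\ \frac12\sum_{i=1}^r e_i\ =\ \deg f,$$
which is impossible.
\end{proof}

\begin{corollary}[Theorem~\ref{main}]\label{joint}
Every word $w\ne1$ has Properties {\bf a} and {\bf b}, and is surjective on $\PSL(2,K)$.
\end{corollary}

\begin{proof}
Replace $w$ by a conjugate that has an expression \eqref{word} with the least possible $k$. If $k\ge2$, then \eqref{cyclic} holds, since otherwise two cyclically adjacent factors could be merged. In this case {\bf a} is Corollary~\ref{propa}, and {\bf b} follows from Lemma~\ref{curve} and Lemma~\ref{simple} with $M=W$.

If $k=1$, which does not occur for $w\in F^{(1)}$, then $w=g_j^m$ with $m\ne0$. Here {\bf a} holds because a matrix in $G$ of trace $\neq\pm2$ is diagonalizable, and so has an $m$th root in $G$. Property {\bf b} holds because
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)^m=\left(\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\right)$.

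It remains to show that $w_G$ contains $z$ or $-z$ for each $z\in G$. For scalar $z$ this is true because $\id\in w_G$. For $\tr z\ne\pm2$ it is true by {\bf a}. Otherwise $z$ and $-z$ are non-scalar, and their traces are $2$ and $-2$ in some order. One of them has the same trace as the matrix provided by {\bf b}, and so lies in $w_G$ by Lemma~\ref{conj}.
\end{proof}

\section{The word $[g_1,g_2]$}\label{example}

The commutator $w=g_1g_2g_1^{-1}g_2^{-1}$ shows why both signs must be allowed in Lemma~\ref{simple}. For this word
$$f=\tr W(t)=t^4+2,\qquad \Delta=t^4(t^4+4).$$
The trace equals $2$ only at $t=0$, where $W(0)=\id$. So the curve $W(t)$ contains no nontrivial unipotent of $G$. At the four simple roots of $\Delta$, however, $W$ is non-scalar of trace $-2$, and its image in $\PSL(2,K)$ is a nontrivial unipotent.

\begin{remark}
For $G=\SL(2,K)$ itself, Corollary~\ref{joint} shows that a word $w\ne1$ can miss at most $-\id$ and one of the two non-central classes of trace $\pm2$. It does not say which of these two classes is attained. For $w\in F^{(1)}\setminus F^{(2)}$, the Magnus embedding shows that the class of trace $2$ is attained \cite[Corollary 5.3]{BZ}. That additional fact is neither used nor reproved here.
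\end{remark}

\begin{thebibliography}{GKP3}

\bibitem[BZ]{BZ} T. Bandman, Yu. G. Zarhin, {\em Surjectivity of certain word maps on $\PSL(2,\mathbb C)$ and $\SL(2,\mathbb C)$}, Eur. J. Math. {\bf 2} (2016), 614--643. Numbering as in arXiv:1407.3447.

\bibitem[BMS]{BMS} G. Baumslag, J. W. Morgan, P. B. Shalen, {\em Generalized triangle groups}, Math. Proc. Cambridge Philos. Soc. {\bf 102} (1987), 25--31.

\bibitem[Bo]{Bo} A. Borel, {\em On free subgroups of semisimple groups}, Enseign. Math. (2) {\bf 29} (1983), 151--164.

\bibitem[GG]{GG} F. Gnutov, N. Gordeev, {\em Recursive sequences of surjective word maps for the algebraic groups $\mathrm{PGL}_2$ and $\SL_2$}, Arch. Math. (2020).

\bibitem[GKP1]{GKP1} N. Gordeev, B. Kunyavski\u\i, E. Plotkin, {\em Word maps, word maps with constants and representation varieties of one-relator groups}, J. Algebra {\bf 500} (2018), 390--424.

\bibitem[GKP2]{GKP2} N. Gordeev, B. Kunyavski\u\i, E. Plotkin, {\em Word maps on perfect algebraic groups}, arXiv:1801.00381.

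\bibitem[GKP3]{GKP3} N. Gordeev, B. Kunyavski\u\i, E. Plotkin, {\em Geometry of word equations in simple algebraic groups over special fields}, arXiv:1808.02303.

\bibitem[JS]{JS} U. Jezernik, J. S\'anchez, {\em On surjectivity of word maps on $\PSL_2$}, arXiv:2101.12534.

\bibitem[Ma]{Ma} R. C. Mason, {\em Diophantine Equations over Function Fields}, London Math. Soc. Lecture Note Series {\bf 96}, Cambridge University Press, 1984.

\bibitem[St]{St} W. W. Stothers, {\em Polynomial identities and Hauptmoduln}, Quart. J. Math. Oxford (2) {\bf 32} (1981), 349--370.

\end{thebibliography}
\end{document}
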